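\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathrm R}}
\def\WW{{\mathrm W}}
\def\Rc{{\mathrm {Rc}}}
\def\Rm{{\mathrm {Rm}}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\def\sC{{\mathsf C}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Bubble Towers and Blow-up Rates of Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Ricci flows on closed four-manifolds whose curvature blows up in finite time faster than a tower of exponentials of any prescribed height. The curvature exceeds such a tower in the scalar curvature as well. The singularities consist of arbitrarily long chains of Ricci-flat orbifolds with alternating orientations. Each of them is contracted by the isotropic curvature of the preceding one.
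\end{abstract}
\maketitle

\section{\textbf{Introduction}}

A solution of the Ricci flow $\partial_tg=-2\Rc$ on a closed manifold $M$ has a maximal interval of existence $[0,T)$. We are interested in how large its curvature can become when $T$ is finite. Following X. Cao and H. Tran \cite{CT}, we write
$$Q(t)=\sup_{M\times\{t\}}|\Rm|,\qquad P(t)=\sup_{M\times\{t\}}|\Rc|,\qquad O(t)=\sup_{M\times\{t\}}|\RR|.$$

R. Hamilton \cite{H82} proved that $Q$ is unbounded, and N. Sesum \cite{Ses} proved the same for $P$. B. Wang \cite{Wan} obtained the estimate $\ln Q(t)\le C+C\int_0^tP$, and Cao and Tran showed that $P/\ln(1+Q)$ is not integrable. The scalar curvature is unbounded for Type I flows \cite{EMT} and for K\"ahler flows \cite{ZZ}. According to two recent preprints, it is always unbounded in dimension four \cite{OA2}, but may stay bounded in high dimensions \cite{OA1}.

These results give no upper bound for $Q$ in terms of $T-t$ or of $O$. To our knowledge, all blow-up rates established so far on closed manifolds are polynomial. The degenerate neckpinches of S. Angenent, J. Isenberg and D. Knopf \cite{AIK} have $Q\sim(T-t)^{-2+2/k}$. Arbitrarily large powers occur in high dimensions, by M. Stolarski \cite{Sto} and by \cite{OA1}. In dimension four, A. Appleton \cite{App} found singularities modeled on the Eguchi--Hanson metric, where the scalar curvature is negligible compared with $|\Rm|$.

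Our main theorem shows that, already in dimension four, no iterated exponential bounds all blow-up rates. Let $\exp_h$ denote the $h$-fold iterate of the exponential function.

\begin{theorem}\label{mt1}
For every $h\ge1$ there is a maximal Ricci flow on a closed four-manifold, with $T<\infty$, such that
$$Q(t)\ \ge\ \exp_h\Big(\frac1{T-t}+\sup_{[0,t]}O\Big)$$
for all $t$ close to $T$. Moreover, $P(t)=(\ln Q(t))^{1+o(1)}$ as $t\to T$.
\end{theorem}

Products with flat tori give such flows in every dimension $n\ge4$. The theorem shows that the extension criterion of \cite{OA2} cannot be upgraded to a bound for $Q$ by a tower of universal height in $O$ and $(T-t)^{-1}$. It also shows that the Ricci curvature can be only logarithmic in the full curvature. The manifold depends on $h$, and we do not determine the blow-up rate of $O$ itself.

Theorem \ref{mt1} follows from a description of the singularity. Here $f\asymp f'$ means that $f/f'$ is bounded above and below by positive constants.

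\begin{theorem}\label{mt2}
For every $N\ge3$ there are non-flat Ricci-flat ALE orbifolds $X_1,\dots,X_N$, a maximal Ricci flow on a closed four-manifold $M$ with $T<\infty$, points $x(t)\in M$, and positive functions $\e_0(t),\dots,\e_N(t)$ with the following properties for $t$ close to $T$ and $1\le k\le N$.

{\bf a}{\em)} $\e_0^2\le C(T-t)$ and $\e_k\le\e_{k-1}^{100}$.

{\bf b}{\em)} $(M,\e_k^{-2}g(t),x(t))$ converges to $X_k$ as $t\to T$, smoothly away from the orbifold point.

{\bf c}{\em)} $-\frac{d}{dt}\ln\e_k\asymp\e_{k-1}^{-2}$.

{\bf d}{\em)} $Q\asymp\e_N^{-2}$, $P\asymp\e_{N-1}^{-2}$, and $O(t)\le C\sup_{[0,t]}\e_0^{-4}$.
\end{theorem}

The mechanism is the following. Glue a small hyperk\"ahler bubble to an orbifold point, and consider a sphere in the bubble that is calibrated by a parallel self-dual form. Let $\omega$ be that form, normalized to unit length. To leading order, the area of the sphere obeys
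\begin{equation}\label{law}
\frac{d}{dt}\ln(\text{Area})=-\Big(\frac{\RR}3-2\WW^+(\omega,\omega)\Big),
\end{equation}
where the right side is an isotropic curvature of the orbifold at that point. Thus a bubble shrinks exponentially at the tip of a Bryant soliton. It also shrinks at a suitable orbifold point of another bubble of the \emph{opposite} orientation, and then it does so on the much shorter time scale of that bubble. Each further bubble contributes one more exponential.

Several ingredients come from earlier work. The role of the self-dual curvature at an orbifold point was found by O. Biquard \cite{Biq} for Einstein metrics. S. Brendle and N. Kapouleas \cite{BK} used Eguchi--Hanson metrics of opposite orientations to construct an ancient flow. A. Deruelle and T. Ozuch \cite{DO} derived laws of the type \eqref{law} in their construction of ancient and immortal flows near orbifold solitons. Our threshold argument follows H.-L. Gu and X.-P. Zhu \cite{GZ}, and our treatment of the region outside the bubbles follows G. Perelman \cite{Per} and B.-L. Chen and Zhu \cite{CZ}. The new ingredients are the chain of orbifolds and a gauge-free estimate that controls all of its scales up to the singular time.

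In Section 2 we construct the orbifolds $X_k$. Section 3 introduces the initial metrics and the conditions to be propagated. Section 4 contains the main estimate and the proof of \eqref{law}. Section 5 treats the outer region, and Section 6 proves the two theorems.

\section{A Chain of Gibbons--Hawking Orbifolds}

We write the curvature operator on $\Lambda^+\oplus\Lambda^-$ as $\left(\begin{smallmatrix}\sA&\sB\\ \sB^t&\sC\end{smallmatrix}\right)$, with $\tr\sA=\tr\sC=\RR/4$. The curvature of the bundle $\Lambda^+$ is a $\Lambda^+$-valued two-form $F$ with self-dual part $\sA$ and anti-self-dual part $\sB$. It carries the same information as the pair $(\WW^+,\Rc)$.

We recall the Gibbons--Hawking construction \cite{GH,Hit}. Given centers $p_j\in\R^3$ with multiplicities $m_j\ge1$, put
$$V=\sum_j\frac{m_j}{2|\xi-p_j|},\qquad g=V|d\xi|^2+V^{-1}\vartheta^2,\qquad d\vartheta=*dV.$$
This is a complete hyperk\"ahler orbifold with a circle action and quotient $\R^3$. The point over $p_j$ has orbifold group $\Z_{m_j}$, and the metric is asymptotically locally Euclidean (ALE) of order four with group $\Z_{\sum m_j}$. The parallel self-dual forms correspond to vectors in $\R^3$. Over a segment that joins two simple centers and meets no other center lies a sphere of self-intersection $-2$. It is holomorphic for the complex structure given by the direction of the segment.

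For $m\ge0$ and $d\ge3$, let $Z_{m,d}$ have a center of multiplicity $m$ at the origin of $\R^3=\R\times\C$, and simple centers at the points $(0,p)$ with $p^d=-1$. If $m\ge1$, let $o$ be the point over the origin. If $m=0$, all references to $o$ are to be ignored. For the complex structure of the first axis,
$$Z_{m,d}=\{xy=z^m(z^d+1)\},$$
where $\xi=(\xi_1,z)$ and $|x|^2,|y|^2=\prod_j(|\xi-p_j|\pm\xi_1)^{m_j}$. Complex conjugation and the exchange of $x$ and $y$ are isometries. So are the maps $(x,y,z)\mapsto(ax,by,cz)$ with $|a|=|b|=1$, $c^d=1$ and $ab=c^m$. Their actions on the tangent cones $\C^2/\Z_m$ at $o$ and $\C^2/\Z_{m+d}$ at infinity are read off from
\begin{equation}\label{cones}
(x,y,z)=(u^m,v^m,uv),\qquad(x,y,z)=(u^{m+d},v^{m+d},uv).
\end{equation}
Since there are simple centers, $Z_{m,d}\setminus o$ is simply connected.

Let $\zeta=e^{2\pi i/3}$, and let $S\subset SO(4)$ be generated by $(u,v)\mapsto(v,u)$ and $(u,v)\mapsto(\bar u,\bar v)$. Call a pair $\{1\}\ne\Gamma\subset H$ of finite groups of diagonal unitary matrices \emph{good} if $S$ normalizes both, $\Gamma$ acts freely on $S^3$, and $\diag(\zeta,1)\in H$. The change of coordinates $v\mapsto\bar v$ reverses the orientation, preserves $S$, and takes good pairs to good pairs.

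Fix $N\ge3$ and let $X_N=Z_{0,3}$. At infinity it has the good pair
$$\Gamma=\langle\diag(\zeta,\bar\zeta)\rangle,\qquad H=\langle\diag(\zeta,1),\diag(1,\zeta)\rangle,$$
and the finite group $G=HS/\Gamma$ acts on it by isometries.

Suppose that $X_{k+1}$ has been defined, with a good pair at infinity and $HS/\Gamma=G$. Apply $v\mapsto\bar v$ to this pair, and then set
$$m=|\Gamma\cap SU(2)|,\qquad d=|\det H|\in3\Z.$$
The group $HS$ acts on $Z_{m,d}$, with $\diag(\alpha,\beta)$ acting as $(\alpha^mx,\beta^my,\alpha\beta z)$. The kernel of this action is $\Gamma\cap SU(2)$. Define
$$X_k=Z_{m,d}/\Gamma,\qquad \tilde X_k=Z_{m,d}.$$
An element of $\Gamma$ with $\alpha\beta\ne1$ has $\alpha^m\ne1\ne\beta^m$. Otherwise its product with some element of $\Gamma\cap SU(2)$ would fix a coordinate axis. Hence it fixes only the origin, both in $Z_{m,d}$ and in the cone at infinity. Lifting the actions of $\Gamma$ and $H$ through the second map in \eqref{cones} therefore gives a good pair at the infinity of $X_k$, again with quotient $G$. This continues the induction down to $k=1$.

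For $0\le k<N$, let $\mathcal C_k=\R^4/\Gamma_k$ be the cone of $X_{k+1}$ at infinity. For $k\ge1$ it is also, $G$-equivariantly, the cone of $X_k$ at $o$, and the two hyperk\"ahler orientations of $\mathcal C_k$ are opposite. In each $X_k$ fix the immersed sphere over one edge of the polygon. We call it the \emph{edge sphere}, and we scale $X_k$ so that it has area one. Let $\varrho$ denote the distance from $o$. On $X_N$, let $\varrho$ be one plus the distance from the $G$-orbit of the edge sphere.

\begin{lemma}\label{models}
Give $X_k$ its hyperk\"ahler orientation.

{\bf a}{\em)} The edge sphere is minimal and has no Jacobi fields. Some lift to $\tilde X_k$ of an element of $G$ acts on the parallel self-dual forms as a rotation of order $d\ge3$, and the calibration of the edge sphere lies in the plane of this rotation.

{\bf b}{\em)} For $k<N$, the eigenvalues of $\WW^-$ at $o$ are $2\lambda_k,-\lambda_k,-\lambda_k$, with $\lambda_k>0$.
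\end{lemma}

\begin{proof}
{\bf a}) The Jacobi fields of a holomorphic curve are the holomorphic sections of its normal bundle \cite{Sim}, which has degree $-2$. The rotation is that of the polygon.

{\bf b}) Before rescaling, $V=\frac m{2|\xi|}+\frac d2+O(|\xi|)$ and $|\xi|\asymp\varrho^2$. The last term of $V$ changes the metric only by $O(\varrho^4)$, so we may drop it. What remains is a quotient of the Taub--NUT metric, which is $U(2)$-invariant. Thus the eigenvalues have the stated form, and $\lambda_k$ is the sectional curvature of a plane invariant under the circle action. Such a plane is tangent to the totally geodesic surface over a ray. With $s=|\xi|$, that surface has metric $Vds^2+V^{-1}d\tau^2$ and Gauss curvature $-\frac12(V^{-1})_{ss}$. At $s=0$ this equals $2d/m^2>0$.
\end{proof}

The purpose of the group $G$ is to make $X_k$ rigid. The first part of the next proof is a known argument; compare \cite{Kro,Min}.

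\begin{lemma}\label{rigid}
Let $Y$ be a complete orbifold with flat $\Lambda^+$, ALE of order four and smooth away from a point $o$. Let $G$ act on $Y$ by isometries, so that the cones at $o$ and at infinity are equivariantly those of $X_k$. Suppose that an equivariant embedding $\Phi$ of $\{\eta<\varrho<\eta^{-1}\}\subset X_k$ into $Y\setminus o$ is a homotopy equivalence, is $\eta$-close to an isometry in $C^{10}$, and changes the distance to $o$ by a factor at most two.

If $\eta$ is small, there is an equivariant homothety from $X_k$ onto $Y$. On compact subsets of $X_k\setminus o$ it becomes arbitrarily close to $\Phi$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $\tilde Y$ be the completed universal cover of $Y\setminus o$. It is hyperk\"ahler, with forms $\omega_1,\omega_2,\omega_3$ and cone $\C^2/\Z_{m+d}$ at infinity. Let $\xi_0$ be the generator of $\diag(e^{it},e^{-it})$ in the ALE chart, cut off. Since $\Delta\xi_0=O(\varrho^{-5})$, there is a unique harmonic vector field $\xi=\xi_0+O(\varrho^{-2})$.

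The functions $\operatorname{div}\xi$ and $\langle d\xi^\flat,\omega_i\rangle$ are harmonic and tend to zero, so they vanish. Hence $\mathcal L_\xi\omega_i$ is anti-self-dual. It has a primitive that is $O(\varrho^{-2})$, so it vanishes by Stokes' theorem. Thus $\xi$ is a triholomorphic Killing field.

Its moment map $\tilde Y\to\R^3$ is proper, and is a submersion away from the isolated zeros of $\xi$. So all orbits are closed, and $\xi$ generates a circle action. The induced map $\tilde Y/S^1\to\R^3$ is a proper local homeomorphism, hence a homeomorphism. The function $|\xi|^{-2}$ is positive and harmonic off a finite subset of $\R^3$, and tends to zero at infinity. Therefore $\tilde Y$ is a Gibbons--Hawking space of total multiplicity $m+d$. One center, of multiplicity $m$, lies below $o$, and the other $d$ centers are simple.

The group of all lifts of $G$ preserves $\pm\xi$, and it acts on $\R^3$ as it does for $X_k$. So it contains a rotation of order $d$ about an axis, and the reflection in a plane perpendicular to this axis. The point below $o$ is their common fixed point. The rotation acts nontrivially on $H_2(\tilde Y\setminus o;\R)$, because it does so on the model, where it rotates the periods. If all centers were on the axis, it would lie in a connected group of isometries and act trivially. Hence some center is off the axis, and the $d$ simple centers form a regular polygon. The reflection forces this polygon into the perpendicular plane. Thus $\tilde Y$ is homothetic to $\tilde X_k$.

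As $\eta\to0$, the lifts of the maps $\Phi$ subconverge to isometries of $\tilde X_k$, and the homothety factors tend to one because $\tilde X_k$ is not flat. Nearby homomorphisms from a finite group to the compact group $\operatorname{Isom}(\tilde X_k)$ are conjugate by an element near the identity. This gives the equivariant homothety.
\end{proof}

We will use three vanishing statements. We write $\Box=\partial_t-\Delta$.

\begin{lemma}\label{liouville}
{\bf a}{\em)} Let $Y$ be $\mathcal C_k$ or $X_k$. Suppose that $\Box u\le0$ and $0\le u\le C(\varrho^{-1/2}+\varrho^{-3/2})$ on $(Y\setminus o)\times I$. If $I=(-\infty,0]$, or if $u$ vanishes at the initial time of $I$, then $u=0$.

{\bf b}{\em)} A nonzero closed self-dual or anti-self-dual form on $\R^4\setminus0$ cannot have coefficients that are homogeneous of a degree in $(-4,0)$.

{\bf c}{\em)} A bounded exact anti-self-dual form on $\tilde X_k\setminus o$ that is $O(\varrho^{-1/2})$ at infinity vanishes.
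\end{lemma}

\begin{proof}
{\bf a}) Near $o$ we have $u=o(\varrho^{-2})$. Using the Green function as a barrier there, we get $u(t)\le e^{(t-t')\Delta}u(t')$. By the Gaussian upper bound, the right side is at most $C(t-t')^{-1/4}$ for $t-t'\ge1$.

{\bf b}) The coefficients are harmonic, so only the degrees $-2$ and $-3$ are in question. A form $\varrho^{-2}\omega$ with $\omega\neq0$ constant is not closed. Inversion takes a solution of degree $-3$ to one of degree $-1$ and of the opposite duality.

{\bf c}) In the ALE chart the Euclidean Laplacian of the form is $O(\varrho^{-6})$. Its expansion at infinity has no terms of degree $-2$ or $-3$, by b), so the form is $O(\varrho^{-3})$. The links of the two ends are rational homology spheres. Hence there is a primitive that is $O(\varrho)$ at $o$ and $O(\varrho^{-2})$ at infinity. Now apply Stokes' theorem.
\end{proof}

\section{Admissible Flows}

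By a \emph{$\kappa$-solution} we mean a non-flat, complete, simply connected, noncollapsed ancient four-dimensional Ricci flow with bounded nonnegative curvature operator and uniformly positive isotropic curvature. We use the following classification.

\begin{theorem}[\cite{BN,BDNS}]\label{class}
Every $\kappa$-solution is a round $S^4$, a round $S^3\times\R$, the Bryant soliton, or Perelman's solution on $S^4$. The last of these is $O(4)\times\Z_2$-invariant and becomes round at its extinction time. Its rescalings at either pole converge to the Bryant soliton as $t\to-\infty$.
\end{theorem}

Pointed $\kappa$-solutions form a compact family modulo scaling \cite{CZ}. We call their quotients by $\Gamma_0\subset SO(4)$ \emph{$\kappa$-models}. The orbifold points are called \emph{tips}, and $\varrho$ is the distance from them, so that $\varrho=\infty$ on the cylinder. At a tip, $\Rm=\frac{\RR}{12}\mathrm{Id}$.

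For small $\delta>0$ we now define initial metrics $g_{\delta,\nu}$, depending continuously on $\nu\in[0,1]$. We first choose a path of $O(4)\times\Z_2$-invariant metrics on $S^4$. Start from the round metric and follow Perelman's solution backward, up to scale, to the time $-1/\delta$. Normalize the equator of the last metric to have radius one. As $\delta\to0$, a region of length $2\ell\to\infty$ around the equator converges to the cylinder. Next multiply the warping function by $1-(1-\theta)\chi(y/\ell)$. Here $y$ is the arclength from the equator, $0\le\chi\le1$ is an even bump function on $(-1,1)$ with $\chi(0)=1$, and $\theta\in(0,1]$. Decrease $\theta$ from $1$ until the scalar curvature at the equator exceeds $1/\delta$ times that at the poles. Finally, scale each metric of the path so that $\min\RR=4$, and divide by $\Gamma_0$.

The derivatives of the factor tend to zero uniformly in $\theta$. So, as $\delta\to0$, any sequence of these metrics, rescaled by the scalar curvature at arbitrary base points, subconverges to a time slice of a $\kappa$-model.

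Now choose positive numbers $\e_1,\dots,\e_N$, independent of $\nu$, such that $\e_k\le\frac12\delta^2\e_{k-1}^{100}$, where $\e_0=\RR(\text{tip})^{-1/2}$. Glue $\e_1X_1$ to a tip, and $\e_{k+1}X_{k+1}$ to the point $o$ of $\e_kX_k$, as follows. In equivariant coordinates on $\mathcal C_k$, the larger piece is $g_{\mathrm{flat}}+h$ with $h=O(|x|^2/\e_k^2)$. The smaller piece is $g_{\mathrm{flat}}+h'$ with $h'=O(\e_{k+1}^4/|x|^4)$. We use the metric
\begin{equation}\label{glue}
g_{\mathrm{flat}}+\chi_1h+\chi_2h',
\end{equation}
where $\chi_1$ cuts $h$ off at the inner radius $|x|\asymp\e_{k+1}$, and $\chi_2$ cuts $h'$ off at the outer radius $|x|\asymp\e_k$. Treat the second tip by reflection. This defines $g_{\delta,\nu}$ on a closed manifold $M$. The metric and its Ricci flow are invariant under $G\times\Z_2$, and we describe only one of the two towers.

By Lemma \ref{models} and the implicit function theorem, the edge spheres continue along the flow as smooth families of immersed minimal spheres $\Sigma_k(t)$, as long as the geometry around them stays close to that of $X_k$. At each time define, for $1\le k\le N$,
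$$\e_k^2=\operatorname{Area}\Sigma_k,\qquad K_k=\e_k^{-2},\qquad r=\e_N+\operatorname{dist}\big(\,\cdot\,,(G\times\Z_2)\Sigma_N\big).$$
Let $K_0=\e_0^{-2}$ be the mean value of $\RR$ over $\{\e_1^{1/4}\le r\le2\e_1^{1/4}\}$. Put $\hat\RR=\RR$ where $r\ge\e_1^{1/4}$, and $\hat\RR=K_0$ elsewhere. We also need the weights
\begin{align*}
w&=K_0(r/\e_0)^{1/2}+\sum_{k=1}^NK_{k-1}\min\{(r/\e_k)^{1/2},(\e_k/r)^{1/2}\},\\
w_\pm&=w+\sum_{k:\ \WW^\pm\not\equiv0\text{ on }X_k}K_k\min\{(r/\e_k)^{1/2},(\e_k/r)^{3}\},
\end{align*}
where the signs refer to a fixed orientation of $M$.

Fix a small $\eta>0$, depending on $N$. An embedding $\Phi$ of a subset of a model into $M$ is a \emph{chart at scale $s$} if $s^{-2}\Phi^*g$ is $\eta$-close to the model metric in $C^{10}$, and the ratio of $\min\{r\circ\Phi/s,\eta^{-1}\}$ to $\min\{\varrho,\eta^{-1}\}$ is within $\sqrt\eta$ of one. We call $\{r\le10\eta\e_0\}$ the \emph{inner region}.

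\begin{definition}
The flow from $g_{\delta,\nu}$ is \textbf{$L$-admissible} on $[0,t]$ if the following conditions hold at every time of this interval.
\begin{itemize}
\item[(A1)] $\e_0\le1$, and $\e_k\le\delta\e_{k-1}^{100}$ for $1\le k\le N$.
\item[(A2)] The inner region is covered by the following equivariant charts, oriented as at time zero. For $1\le k\le N$ there is a chart at scale $\e_k$ on $\{\eta<\varrho<\eta^{-1}\}\subset X_k$, in which $\Sigma_k$ is $\eta$-close in $C^3$ to the edge sphere. For $0\le k<N$ and $\e_{k+1}/(10\eta)\le s\le10\eta\e_k$ there is a chart at scale $s$ on $\{\frac12<\varrho<2\}\subset\mathcal C_k$.
\item[(A3)] Every $x$ with $r(x)\ge2\eta\e_0$ is the image of a point $y$ of a $\kappa$-model, under a chart at scale $\RR(x)^{-1/2}$ defined on $B(y,\eta^{-1})\cap\{\varrho>\eta\}$. Moreover, $|\Rm-\frac{K_0}{12}\mathrm{Id}|\le\eta K_0$ on $\{\e_1^{1/4}\le r\le10\eta\e_0\}$.
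\item[(A4)] In the inner region, $r|\nabla\Rc|\le Lw$ and $r|\nabla\WW^\pm|\le Lw_\pm$.
\end{itemize}
\end{definition}

Until $L$ is fixed, the constants $c,C>0$ depend only on $N$ and $\eta$, and $\delta$ is small depending on $L$.

The curvature of \eqref{glue} is the sum of the curvatures of the two pieces, up to an error $O(K_k\e_{k+1}^4r^{-4})$ with the corresponding derivative bounds. Therefore
\begin{equation}\label{initial}
r^j|\nabla^j\Rc|\le C_jw,\qquad r^j|\nabla^j\WW^\pm|\le C_jw_\pm\qquad(j\ge1,\ t=0).
\end{equation}
In particular, all four conditions hold initially, with room to spare, if $L$ is large and $\delta$ is small. Because of \eqref{initial}, the Shi and Schauder estimates below hold up to the initial time.

\begin{lemma}\label{basic}
Consider an $L$-admissible flow, and the part of the inner region where $\e_{k+1}\le r\le\e_k$, with $0\le k<N$. Put $p=(\e_{k+1}/r)^{1/2}$, $q=(r/\e_k)^{1/2}$ and $K_{-1}=K_0$. Let $\WW'$ be the half of the Weyl tensor that vanishes on $X_{k+1}$, and $\WW''$ the other half. Their weights $w'$ and $w''$, and the weight $w$, satisfy
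\begin{equation}\label{weights}
w\asymp K_{k-1}q+K_kp,\qquad w'\asymp K_k(p+q),\qquad w''\asymp w+\e_{k+1}r^{-3},
\end{equation}
and we have
\begin{equation}\label{czero}
|\Rc|\le CL(K_{k-1}+w),\qquad|\WW'|\le CLK_k,\qquad|\WW''|\le CL(K_{k-1}+w'').
\end{equation}
In particular, $r^2|\Rm|\le CL(p^2+q^4)$. On the whole inner region, and for $1\le k\le N$,
\begin{equation}\label{motion}
\begin{gathered}
|\Rc|\le CK_0+\delta^{1/20}r^{-1/4},\qquad|\partial_tr|\le C(K_0r+\delta^{1/20}r^{3/4}),\\
|(\ln\e_k)'|\le CLK_{k-1}.
\end{gathered}
\end{equation}
Finally, $\hat\RR$ changes by a factor at most two on every parabolic neighborhood of radius $c\hat\RR^{-1/2}$, both forward and backward in time.
\end{lemma}

\begin{proof}
By (A1), the terms omitted in \eqref{weights} are dominated by those displayed. By (A2), every inner point is joined to $\{r=10\eta\e_0\}$ by a path that has length at most $Cs$ in each shell $\{s\le r\le2s\}$. Integrating (A4) along this path, and using (A3) at its end, gives \eqref{czero}.

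We have $K_{k-1}\e_k^{1/4}\le\delta^{1/4}$ and $K_0\e_1^{1/16}\le\delta^{1/16}$. So \eqref{czero} gives the Ricci bound in \eqref{motion} for $r\le\e_1^{1/4}$, and (A3) gives it elsewhere. Since $\Sigma_k$ is minimal,
\begin{equation}\label{area}
(\e_k^2)'=-\int_{\Sigma_k}\tr_{\Sigma_k}\Rc,
\end{equation}
which proves the bound for $(\ln\e_k)'$. The Jacobi operator of $\Sigma_N$ is invertible, so the normal speed of $\Sigma_N$ is at most $CLK_{N-1}\e_N$. Adding the integral of $|\Rc|$ along a minimizing geodesic gives the bound for $\partial_tr$.

By (A3), $|\nabla\RR|\le C\RR^{3/2}$ and $|\partial_t\RR|\le C\RR^2$ where $r\ge2\eta\e_0$. Also $\RR/K_0=1+O(\eta)$ on $\{\e_1^{1/4}\le r\le10\eta\e_0\}$. By continuity, a point with $r=5\eta\e_0$ stays in both of these regions for a time $c/K_0$. The last assertion follows.
\end{proof}

\begin{lemma}\label{inner}
Fix $L$. Consider flows that are $L$-admissible on $[0,t_i]$, and suppose that all the ratios $\e_k/\e_{k-1}$ at time $t_i$ tend to zero. Rescale parabolically by a length $s_i$ at time $t_i$.

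If $s_i=\e_k$ with $k\ge1$, the flows converge to the static flow on $X_k$, and $\Sigma_k$ converges to the edge sphere. If $\e_{k+1}\ll s_i\ll\e_k$, they converge to $\mathcal C_k$. The convergence is equivariant and smooth away from $o$, and $r/s_i\to\varrho$.
\end{lemma}

\begin{proof}
By (A2), $r^2|\Rm|\le C$ in the inner region. By \eqref{motion} and Shi's estimates, a subsequence converges smoothly, away from $r=0$, to a static Ricci-flat limit. The set $\{r\le\theta s_i\}$ has diameter at most $C\theta s_i$, so the completion adds at most one point $o$.

By (A2) the ends of the limit are unions of almost flat annuli, and so they are topological products. By \eqref{czero} the curvature is bounded near $o$ and is $O(\varrho^{-3})$ at infinity. A noncollapsed Ricci-flat metric with such ends extends over $o$ as an orbifold and is ALE of order four \cite{BKN,Ban}. Its two cones are equivariantly close to the model cones. Hence they are isomorphic to them, since nearby representations of a finite group are conjugate.

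If $\e_{k+1}\ll s_i\ll\e_k$, the limit is flat by Lemma \ref{basic}, so it is $\mathcal C_k$. If $s_i=\e_k$, then \eqref{czero} shows that the half of the Weyl tensor that vanishes on $X_k$ also vanishes on the limit. So Lemma \ref{rigid} applies. The limit of $\Sigma_k$ is a minimal sphere close to the edge sphere, and therefore equal to it. Its area is one, so the homothety is an isometry.
\end{proof}

\section{Weighted Estimates and Isotropic Curvature}

We can now prove the main estimate.

\begin{proposition}\label{main}
There is a constant $L$ such that, for all small $\delta$ and all $\nu$, every $L$-admissible flow satisfies {\em(A4)} with $L/2$ in place of $L$.
\end{proposition}

\begin{proof}
Otherwise there are $L_i\to\infty$ and flows that are $L_i$-admissible on $[0,t_i]$, for which one of the improved inequalities fails at a point $(x_i,t_i)$. For each $i$ we may take $\delta_i$ as small as we please. By Lemma \ref{inner}, we may thus assume that at all times the geometry on $\{L_i^{-10}\le r/\e_k\le L_i^{10}\}$ is as close to that of $X_k$ as we please. The conclusions of that lemma then hold along our sequence.

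Use the curvature of the models on these regions, (A3) for $r\ge\e_1^{1/4}$, and Lemma \ref{basic} elsewhere. In the notation of that lemma we obtain
\begin{equation}\label{smallrm}
r^2|\Rm|\le C(p+q)^{3/2},
\end{equation}
with $C$ independent of $i$. Put $s_i=r(x_i,t_i)$. After passing to a subsequence there are three cases.

\smallskip
{\bf Case 1}: $s_i\asymp\e_0$. By (A3) and Shi's estimates, $r|\nabla\Rm|\le C'K_0\le C''w$ at $(x_i,t_i)$, with constants independent of $i$. This is a contradiction.

\smallskip
{\bf Case 2}: $\e_{k+1}\ll s_i\ll\e_k$. The rescaled flows converge to $\mathcal C_k$. On bounded intervals of rescaled time, the weights at a given radius change by at most a fixed factor. Indeed, $K_{k-1}$ and $K_k$ do so by Lemma \ref{basic}, and so does $\e_{k+1}$ if $L_iK_ks_i^2\to0$. If instead $s_i\ge c\e_kL_i^{-1/2}$, then by (A1) all the terms containing $\e_{k+1}$ are negligible throughout the interval. The same applies to the right side of \eqref{smallrm}, which therefore bounds the scale-invariant derivatives of $\Rm$ as well.

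Let $E$ be one of $\Rc$, $(\WW^+,\Rc)$, $(\WW^-,\Rc)$, and let $w_E$ be its weight. In each case $\Box E=\Rm*E$, so
$$\Box\nabla E=\Rm*\nabla E+\nabla\Rm*E.$$
Lemma \ref{basic} gives $|E|\le CL_iw_E/(p+q)$. Hence
\begin{equation}\label{forcing}
(r^2|\Rm|+r^3|\nabla\Rm|)\,|E|\le C(p+q)^{1/2}L_iw_E=o(L_iw_E).
\end{equation}
By parabolic estimates, $s_i\nabla E/(L_iw_E(x_i,t_i))$ subconverges smoothly to a solution $U_E$ of the heat equation on the punctured cone. This solution is either ancient or, by \eqref{initial}, zero at its initial time.

For $E=\Rc$ we have $|U_E|\le C(\varrho^{-1/2}+\varrho^{-3/2})$, so $U_E=0$ by Lemma \ref{liouville}a).

Now let $U$ be the corresponding limit of $\nabla\WW^\pm$ at the final time, lifted to $\R^4\setminus0$. By \eqref{forcing} its derivative is symmetric, so $U=\nabla U_0$ for a section $U_0$ of $\Lambda^\pm\otimes\Lambda^\pm$. Since $w\le w_\pm$ and $U_{\Rc}=0$, the Bianchi identity gives $\operatorname{div}U_0=0$. Thus $U_0$ is a triple of closed self-dual or anti-self-dual forms, and
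$$|\nabla U_0|\le C(\varrho^{-1/2}+\varrho^{-4}).$$
Its expansion in homogeneous harmonic functions contains only degrees in $[-3,\frac12]$. By Lemma \ref{liouville}b), $U_0$ is constant. So all three limits vanish, which contradicts the choice of $x_i$.

\smallskip
{\bf Case 3}: $s_i\asymp\e_k$ with $k\ge1$. Use the hyperk\"ahler orientation of $X_k$. The inequality for $\WW^-$ cannot fail, by smooth convergence and because $w_-\ge cK_k$ here.

The tensors $F/(L_iK_{k-1}(t_i))$ subconverge to a bounded limit $F_\infty=(\sA_\infty,\sB_\infty)$ on $X_k\setminus o$, with
$$\varrho|\nabla F_\infty|\le C\min\{\varrho^{1/2},\varrho^{-1/2}\}.$$
In the rescaled metrics $F$ has size $\tau_i=L_iK_{k-1}\e_k^2\to0$. The evolution equation $\Box\sA=\sA*\sA+\sB*\sB$ does not involve $\WW^-$, so $\Box\sA_\infty=0$. Since $\Lambda^+$ is flat and $\Rc=0$ on $X_k$, the function $|\nabla\sA_\infty|$ is a subsolution. By Lemma \ref{liouville}a), $\sA_\infty$ is parallel.

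We claim that $F_\infty$ is exact on $\tilde X_k\setminus o$. It is closed by the Bianchi identity. By the Hurewicz theorem it suffices to integrate it over maps $S^2\to\tilde X_k\setminus o$. Pull back the connection on $\Lambda^+$ by such a map; its curvature is $O(\tau_i)$. In radial gauges on the two hemispheres, the connection forms are $O(\tau_i)$ and the transition function is $O(\tau_i)$-close to a constant in $C^1$. So there is a global gauge with connection form $a=O(\tau_i)$. In this gauge
$$\int_{S^2}F=\int_{S^2}(da+a\wedge a)=O(\tau_i^2).$$
The frames subconverge to a parallel frame. Dividing by $\tau_i$ proves the claim.

Finally, for fixed small $\theta$ we have $|F|\le CK_{k-1}$ on $\{r=\theta\e_{k-1}\}$, with $C$ independent of $L_i$. This follows from Lemma \ref{inner}, or from (A3) if $k=1$. Integrating (A4) inward from there gives $|F_\infty|\le C(\varrho^{-1/2}+\theta^{1/2})$ for $\varrho\ge1$. Let $\theta\to0$. Then the parallel tensor $\sA_\infty$ vanishes, and Lemma \ref{liouville}c) gives $\sB_\infty=0$. This again contradicts the choice of $x_i$.
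\end{proof}

From now on we fix this $L$, speak simply of admissible flows, and let constants depend on $L$. The argument of Case 3 also proves \eqref{law}.

\begin{proposition}\label{rate}
Put $\gamma_1=\frac13$, and $\gamma_k=2\lambda_{k-1}$ for $k\ge2$. For admissible flows,
$$(\ln\e_k^2)'=-(\gamma_k+o(1))K_{k-1},$$
uniformly as $\delta\to0$ and $t/\e_k(t)^2\to\infty$.
\end{proposition}

\begin{proof}
Take any such sequence. As in Case 3, $F/K_{k-1}(t_i)$ subconverges to an ancient solution $F_\infty$ on $X_k\setminus o$. Its part $\sA_\infty$ is parallel, and $F_\infty$ is exact on the cover.

By (A4), the eigenvalues of $\sA/K_{k-1}$ vary by at most $C\theta^{1/2}+o(1)$ on the region $\{\e_k/\theta\le r\le\theta\e_{k-1}\}$. If $k\ge2$, it follows that at the final time $\sA_\infty$ has the same eigenvalues as the corresponding block of $X_{k-1}$ at $o$. The orientations are opposite, so these eigenvalues are $2\lambda_{k-1},-\lambda_{k-1},-\lambda_{k-1}$. If $k=1$, the limit at scale $\e_0$ is a $\kappa$-model with $\RR=1$ at the tip, by Lemma \ref{outer} below, whose proof does not use this proposition. Then $\sA_\infty=\frac1{12}\mathrm{Id}$.

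Write the tangent plane of $\Sigma_k$ as $e_1\wedge e_2=(\omega+\omega^-)/\sqrt2$, with unit forms $\omega\in\Lambda^+$ and $\omega^-\in\Lambda^-$. Then
\begin{align*}
\tr_{\Sigma_k}\Rc&=\tfrac12\RR+\RR_{1212}-\RR_{3434}\\
&=2\tr\sA-2\sA(\omega,\omega)+2\sqrt2\,\langle\Rm(e_1\wedge e_2),\omega\rangle.
\end{align*}
On the edge sphere $\omega$ is parallel. So in the limit the integral of the last term is a period of $F_\infty$, which is zero. By \eqref{area},
$$(\ln\e_k^2)'/K_{k-1}\longrightarrow-2\tr\sA_\infty+2\sA_\infty(\omega,\omega).$$
For $k=1$ the limit is $-\frac13$. For $k\ge2$, the matrix $\sA_\infty$ commutes with the rotation of Lemma \ref{models}a), so it is scalar on the plane of that rotation. This plane is therefore the eigenspace of $-\lambda_{k-1}$, and it contains $\omega$. The limit is $-2\lambda_{k-1}$.
\end{proof}

\section{The Outer Region}

The next lemma is a canonical neighborhood theorem in which the towers play the role of orbifold points. Step 2 of the proof uses a pinching argument of Hamilton \cite{H97} in the manner of \cite{CL}. Steps 3 and 4 are those of \cite[Theorem 12.1]{Per} and \cite[Theorem 4.1]{CZ}.

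\begin{lemma}\label{outer}
Consider flows that are admissible on $[0,t_i]$, with $\delta_i\to0$, and rescale them by $\hat\RR(x_i,t_i)$ at arbitrary points $x_i$. Then a subsequence converges to a $\kappa$-model on the whole limiting time interval. The towers that stay at bounded distance collapse to the tips. Elsewhere the convergence is smooth, and $\hat\RR\to\RR$ locally uniformly.
\end{lemma}

\begin{proof}
{\bf Step 1}: \emph{local limits.} Consider parabolic neighborhoods on which the rescaled $\hat\RR$ is bounded above and below. By Lemma \ref{basic} there is such a neighborhood of definite size around every point. By (A2) and (A3), the flows subconverge on it away from the towers. Each tower collapses to a point, which is fixed in time by \eqref{motion}. Near this point the limit has tangent cone $\mathcal C_0$ and bounded curvature, and $|\nabla\Rm|\le C\varrho^{-1/2}$ by (A4).

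On the local cover the metric extends over the point in $C^{1,\alpha}$ \cite[\S5]{BKN}. The function $|\nabla\Rm|$ satisfies $\Box u\le Cu$ and is $o(\varrho^{-3/2})$. So it is bounded, by comparison with the barrier $|x|^{-3/2}$. If $\nabla^j\Rm$ is bounded, then $|\nabla^{j+1}\Rm|=O(\varrho^{-1})$ by local estimates, and the same argument shows that it is bounded too. Hence the limit is a smooth orbifold Ricci flow.

By (A4), the curvature varies by at most $(C\theta^{1/2}+o(1))K_0$ on $\{\e_1^{1/4}\le r\le\theta\e_0\}$. So it converges uniformly on $\{r\ge\e_1^{1/4}\}$, and $\hat\RR\to\RR$.

\smallskip
{\bf Step 2}: \emph{local limits have nonnegative curvature operator.} Let $a_j$ and $c_j$ be the eigenvalues of $\sA$ and $\sC$, and $b_j$ the singular values of $\sB$, in increasing order. The $\kappa$-models are conformally flat, so by (A3) all $a_j$ and $c_j$ are close to $\RR/12$. Put
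$$f_1=\frac{b_3}{\sqrt{a_1c_1}},\qquad f_2=\frac{b_2+b_3}{\sqrt{(a_1+a_2)(c_1+c_2)}}.$$
Let $f_j^*$ be the supremum of $f_j$ over all local limits of all sequences. It is attained, by a diagonal argument. At the initial time $f_j\le1$. So if $f_j^*>1$, it is attained at a point that has a backward parabolic neighborhood. As $f_j$ is a convex function of $\Rm$ divided by a concave one, its derivative under Hamilton's ODE is nonnegative at that point. Up to a common factor, this ODE gives \cite{H86,H97}
\begin{gather*}
(\ln b_3)'\le a_3+c_3+\frac{2b_1b_2}{b_3},\qquad(\ln a_1)'\ge\frac{a_1^2+b_1^2+2a_2a_3}{a_1}\ge2b_1+2a_3,\\
(\ln(b_2+b_3))'\le a_3+c_3+2b_1,\\
(\ln(a_1+a_2))'\ge2a_3+\frac{a_1^2+a_2^2+b_1^2+b_2^2}{a_1+a_2}\ge2b_1+2a_3,
\end{gather*}
and the same inequalities hold for the $c_j$.

Equality for $f_1$ forces $a_1=a_2=b_1=c_1=c_2$ and $b_2=b_3$, so that $f_2=f_1$. Equality for $f_2$ forces $a_1=a_2=b_1=b_2=c_1=c_2$, so that $f_2=\frac12(1+f_1)$. Thus $f_1^*>1$ would give $f_1^*\le f_2^*\le\frac12(1+f_1^*)$, which is absurd. Hence $b_3^2\le a_1c_1$, and $\Rm\ge0$.

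\smallskip
{\bf Step 3}: \emph{the final time slice.} We claim that $\hat\RR$ is bounded at bounded distance from $x_i$. Otherwise we obtain an incomplete limit with $\Rm\ge0$, containing a minimizing geodesic of finite length along which $\RR\to\infty$. By (A3), the end of this geodesic lies in a union of necks and meets no tip. As in the proofs cited above, blowing up this end gives a piece of a non-flat metric cone. By Steps 1 and 2, that piece is the final slice of a Ricci flow with $\Rm\ge0$. This is also true if it occurs at the initial time, since it then lies in a $\kappa$-model. Hamilton's strong maximum principle \cite{H86} excludes such a cone. This proves the claim, and the bound is uniform because the sequence was arbitrary.

The final slices therefore converge to a complete orbifold with $\Rm\ge0$. By (A3) it is made of necks $S^3/\Gamma_0\times I$ and caps $D^4/\Gamma_0$. So it is the quotient by $\Gamma_0$ of a manifold diffeomorphic to $S^3\times\R$, $\R^4$ or $S^4$. Its curvature is bounded, since a complete manifold of nonnegative curvature contains no arbitrarily small necks \cite[Proposition 2.2]{CZ}.

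\smallskip
{\bf Step 4}: \emph{earlier times.} Suppose that the limit exists on $(-\tau,0]$, with $\tau<\infty$ and with bounded curvature on compact subintervals. We work on the manifold cover. By (A3), the group $\Gamma_0$ moves a point $y$ by at most $C\RR(y,t)^{-1/2}$ at time $t$. Distances are nonincreasing, so the same bound holds for the displacement at time $0$. Hence $\RR$ is bounded on $(-\tau,0]$ at all points outside a fixed small neighborhood of the tips.

Hamilton's Harnack inequality gives $\RR\le C/(t+\tau)$, so distances change by a bounded amount \cite[Lemma 8.3]{Per}. The uniform bound of Step 3 now controls $\RR$ near the tips as well. By Step 1, the limit extends beyond $-\tau$, or up to the initial time if this is reached first.

If the limit is ancient, it is noncollapsed and has uniformly positive isotropic curvature, by (A3). Then it is a $\kappa$-model by Theorem \ref{class}. Otherwise it starts from a time slice of a $\kappa$-model, and it coincides with that model by uniqueness \cite{CZu}.
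\end{proof}

It follows that a single quantity governs admissibility. Put
$$z(t)=\ln\frac{\e_1(t)^2K_0(t)^{100}}{\e_1(0)^2K_0(0)^{100}}.$$

\begin{proposition}\label{persist}
For small $\delta$ and all $\nu$, the flow from $g_{\delta,\nu}$ is admissible as long as it exists and $z\le\ln(1/\delta)$. This time interval is bounded.
\end{proposition}

\begin{proof}
We argue by continuity, and check that each condition holds with room to spare.

At the radii $\varrho\asymp\eta$ and $\varrho\asymp\eta^{-1}$, the relevant models differ from their cones by $O(\eta^2)$. So Lemmas \ref{inner} and \ref{outer} improve (A2) and (A3). Here we use that the action of $G$ near a tip is linear in normal coordinates, and hence conjugate to the standard one. Proposition \ref{main} improves (A4).

Let $\mu(t)=\inf\hat\RR(\cdot,t)$. We claim that $\mu(t+c/\mu(t))\ge(1+c/4)\mu(t)$. If this failed along a sequence with $\delta\to0$, Lemma \ref{outer} would give a $\kappa$-model that violates the maximum principle for $\Box\RR\ge\RR^2/2$. At the intermediate times $\mu\ge\mu(t)/2$, by Lemma \ref{basic}. Since $\mu(0)\ge3$, we get $K_0\ge\frac32$, and the time interval is bounded.

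The inequality in (A1) for $k=1$ follows from the bound on $z$. Let $k\ge2$. By Proposition \ref{rate} there is a constant $C'$ such that, for $t\ge C'\e_k(t)^2$,
$$(\ln\e_k-100\ln\e_{k-1})'\le-cK_{k-1}+CK_{k-2}<0.$$
By \eqref{motion}, $(\e_k^2)'\to0$ uniformly as $\delta\to0$. So the remaining times satisfy $t\le2C'\e_k(0)^2$, and up to then $\ln\e_k$ and $\ln\e_{k-1}$ change by $o(1)$.
\end{proof}

\section{The Threshold Solution}

We first show that $z$ can become large only if the outer region becomes round.

\begin{lemma}\label{exit}
There is a constant $D>0$ such that the following holds for small $\delta$ and all $\nu$. If $z$ reaches $D$ for the first time at $t$, then $\hat\RR\le2K_0$ everywhere at time $t$, and $z>D$ at some later time up to which the flow is admissible.
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence with $D_i\to\infty$ and $\ln(1/\delta_i)\ge2D_i$. Rescale at a tower at the first hitting time, and let $\RR_*(t)$ be the scalar curvature at the tip of the limiting $\kappa$-model. By Proposition \ref{rate} and \eqref{motion}, $z-D_i$ converges locally uniformly to
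$$z_\infty(t)=100\ln\RR_*(t)+\frac13\int_t^0\RR_*.$$
Thus $z_\infty\le0$ for $t\le0$. The limit is ancient, because $D_i\to\infty$.

On the Bryant soliton $z_\infty>0$ for $t<0$. On Perelman's solution $\RR_*'/\RR_*^2\to0$ as $t\to-\infty$, so $\int_{-\infty}^0\RR_*=\infty$ and $z_\infty\to+\infty$. Hence the limit is round, and $\hat\RR\le2K_0$ for large $i$.

By Lemma \ref{basic} and Proposition \ref{persist}, the flows continue admissibly for a further rescaled time $c$, and the limit stays round. There $\RR_*'=\RR_*^2/2$, so $z_\infty(c)>0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{threshold}
For small $\delta$ there is a parameter $\nu$ whose flow is admissible on its maximal interval $[0,T)$, with $T<\infty$, $\hat\RR\le CK_0$ and $K_0(t)\ge c/(T-t)$.
\end{proposition}

\begin{proof}
Choose $C_1$ large. If $\hat\RR(x)\ge C_1K_0/4$, the chart (A3) around $x$ stays far from the tips. So it is nearly cylindrical near $x$, and $\partial_t\RR\ge\RR^2/2$ at $x$.

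Let $I_1$ be the set of $\nu$ for which $z$ reaches $D$. Let $I_2$ be the set of $\nu$ for which $\sup\hat\RR>C_1K_0$ at some time $t$, with $z<D$ on $[0,t]$. Both sets are open, by continuous dependence on the initial metric and by Lemma \ref{exit}.

They are disjoint. Indeed, let $\nu\in I_2$, with $t$ as above. The scalar curvature at the distinguished point increases, and it would become infinite within the time $2/(C_1K_0(t))$. In this time $K_0$ at most doubles. So $\sup\hat\RR\ge C_1K_0/2$ at all later admissible times, and $z$ never reaches $D$, by Lemma \ref{exit}.

By construction $1\in I_2$. As $\delta\to0$, the flows with $\nu=0$ converge to the round solution on compact subintervals of its lifespan. On that solution $z=(100-\frac23)\ln(K_0(t)/K_0(0))$, which is unbounded. So $0\in I_1$.

Hence some $\nu\in[0,1]$ lies in neither set. By Proposition \ref{persist}, its flow is admissible on $[0,T)$ and $T<\infty$. Also $\hat\RR\le C_1K_0$. Suppose that $K_0(t)<c/(T-t)$ at some time. Then $K_0$ is bounded up to $T$, by Lemma \ref{basic}. By \eqref{motion}, so are $K_1,\dots,K_N$ in turn, and therefore so is $Q$. This contradicts the maximality of $T$.
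\end{proof}

\begin{proof}({\bf Theorem \ref{mt2}})
Fix a small $\delta$, take the flow of Proposition \ref{threshold}, and choose $x(t)\in\Sigma_N(t)$. Part a) has been proved. Since $\e_0\to0$, all the ratios $\e_k/\e_{k-1}$ tend to zero, and Lemma \ref{inner} gives b). Proposition \ref{rate} gives c).

The bounds $Q\le CK_N$ and $P\le CK_{N-1}$ follow from \eqref{czero} and $\hat\RR\le CK_0$. The reverse bounds follow from b), c) and \eqref{area}.

It remains to bound the scalar curvature inside the towers. Let $\mathcal H(x,t;y,s)$ be the heat kernel of the flow. It has unit mass in $y$, and $\mathcal H\le C(t-s)^{-2}$ with a constant that depends only on $g(0)$ and $T$ \cite{ZQ}. Thus its $L^{4/3}$ norm in $y$ is at most $C(t-s)^{-1/2}$. By \eqref{motion}, $|\Rc|^2\le C(K_0^2+r^{-1/2})$ in the inner region, and $|\Rc|^2\le CK_0^2$ elsewhere. By (A2), $\operatorname{Vol}\{r\le s\}\le Cs^4$ in the inner region, so $r^{-1/2}$ is bounded in $L^4$ there. Since $\Box\RR=2|\Rc|^2$, we conclude that
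\[
O(t)\le O(0)+C\int_0^t\big(K_0(s)^2+(t-s)^{-1/2}\big)\,ds\le C\sup_{[0,t]}K_0^2.\qedhere
\]
\end{proof}

\begin{proof}({\bf Theorem \ref{mt1}})
Apply Theorem \ref{mt2} with $N=h+2$, and let $t$ be close to $T$. For $k\ge1$ the function $K_k$ increases to infinity, and
$$(\ln K_k)'\le CK_{k-1}\le CK_k^{1/100}.$$
So $K_k\ge K_k(t)/2$ on an interval of length $cK_k(t)^{-1/100}$ that ends at $t$. For $k<N$, integrating $(\ln K_{k+1})'\ge cK_k$ over this interval gives
\begin{equation}\label{step}
\ln K_{k+1}(t)\ge cK_k(t)^{99/100}\ge K_k(t)^{1/2}.
\end{equation}
Hence the numbers $y_k=K_k(t)^{1/4}$ satisfy $y_{k+1}\ge\exp(y_k^2/4)\ge\exp y_k$.

On the other hand, $\sup_{[0,t]}K_0\le K_1(t)^{1/100}$, so
$$\frac1{T-t}+\sup_{[0,t]}O\le CK_1(t)^{1/50}\le y_1.$$
Since $Q(t)\ge cK_N(t)\ge y_N\ge\exp_h(y_1)$, the first assertion follows.

For the second assertion, run the argument for \eqref{step} with $k=N-1$ on an interval of length $c/K_{N-2}(t)$. Together with c) it gives
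$$cK_{N-1}/K_{N-2}\le\ln K_N\le CK_{N-1}.$$
By \eqref{step}, $K_{N-2}\le(\ln K_{N-1})^2$. As $Q\asymp K_N$ and $P\asymp K_{N-1}$, we obtain $P=(\ln Q)^{1+o(1)}$.
\end{proof}

\end{document}
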